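\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\snorm}[1]{\lVert#1\rVert}
\newcommand{\nint}[1]{\lfloor#1\rceil}
\newcommand{\eps}{\varepsilon}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}

\begin{document}

\title{Bounds for Szemer\'edi's Theorem along Generalized Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\ldots,P_k$ be admissible generalized polynomials, such as $n\lfloor\alpha n\rfloor$ or $\lfloor\beta n\lfloor\gamma n^2\rfloor+1/2\rfloor$. We show that if $A\subseteq\{1,\ldots,N\}$ contains no configuration $x,x+P_1(n),\ldots,x+P_k(n)$ with $n\ge1$, then
\[|A|\ll N(\log\log\log\log\log N)^{-c}.\]
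This is a quantitative form of a theorem of Bergelson and McCutcheon, and it requires no Diophantine assumption on the coefficients. The proof is a density increment on progressions of high rank generated by bracket monomials.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}
Write $[N]=\{1,\ldots,N\}$. Given $P_1,\ldots,P_k\colon\mb{Z}\to\mb{Z}$, let $r_{P_1,\ldots,P_k}(N)$ be the largest size of a subset of $[N]$ containing no configuration
\begin{equation}\label{eq:pattern}
x,\ x+P_1(n),\ \ldots,\ x+P_k(n)\qquad(n\ge1).
\end{equation}
For $P_i(n)=in$, Szemer\'edi \cite{Sze75} proved that this quantity is $o(N)$. Gowers \cite{Gow01} saved a power of $\log\log N$, Leng, Sah, and Sawhney \cite{LSS} improved the saving to $\exp((\log\log N)^c)$, and a recent preprint of OpenAI \cite{OAI26} gives quasipolynomial bounds.

Bergelson and Leibman \cite{BL96} extended Szemer\'edi's theorem to all $P_i\in\mb{Z}[n]$ with $P_i(0)=0$. Their proof gives no rate, and Gowers \cite[Problem~11.4]{Gow01a} asked for one. Rates are known for $k=1$, beginning with S\'ark\"ozy \cite{Sar78}, for monomials of a common degree by Prendiville \cite{Pre17}, for distinct degrees by Peluse and Prendiville \cite{PP24} and Peluse \cite{Pel20}, and for multiples of a single polynomial by Altman and Sawhney \cite{AS25}. Recently Bychawski, G{\l}owacki, and Spyrydonov \cite{BGS26} proved
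\[r_{n,2n,n^3}(N)\ll N\exp(-(\log\log\log N)^c).\]

The qualitative theorem holds for a much larger class of functions. The \emph{generalized polynomials} form the smallest ring of functions $\mb{Z}\to\mb{Z}$ which contains $\mb{Z}[n]$ and is closed under
\begin{equation}\label{eq:floor}
(P_1,\ldots,P_r)\mapsto\lfloor\theta_1P_1+\cdots+\theta_rP_r+\kappa\rfloor\qquad(\theta_1,\ldots,\theta_r,\kappa\in\mb{R}).
\end{equation}
The \emph{admissible} ones form the smallest ideal of this ring which contains $n$ and is closed under \eqref{eq:floor} with $0<\kappa<1$. Admissibility takes the place of the condition $P(0)=0$. For instance $nP(n)$ is admissible for every generalized polynomial $P$, and so is the integer nearest to a real polynomial without constant term. Following work of Bergelson, H{\aa}land Knutson, and McCutcheon \cite{BHM06}, Bergelson and McCutcheon \cite{BM10} proved a multiple recurrence theorem for this class, which gives
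\[r_{P_1,\ldots,P_k}(N)=o(N).\]
Their argument uses ergodic theory and idempotent ultrafilters. We know of no earlier explicit bound even for $x,x+n\lfloor\alpha n\rfloor,x+2n\lfloor\alpha n\rfloor$ with $\alpha$ irrational.

Our main result gives a bound for every admissible family. Let $\log_5$ denote the five-fold iterated logarithm.
\begin{theorem}\label{thm:main}
Fix admissible generalized polynomials $P_1,\ldots,P_k$. There is $c>0$ such that
\[r_{P_1,\ldots,P_k}(N)\ll N(\log_5N)^{-c}.\]
\end{theorem}
Applying the theorem to the family $P_i(n_0n)$ shows that one may also require $n\ge n_0$ for any fixed $n_0$. The theorem of \cite{BM10} covers subsets of $\mb{Z}^m$ as well; we treat only subsets of $\mb{Z}$.

\subsection{Proof outline and techniques}\label{sub:outline}
\subsubsection{Progressions which support the configuration}
A density increment argument passes to a progression whose step $q$ is far larger than its length $L$. Such a progression contains no copy of $x,x+n,x+n^2$. We therefore work on sets of the form
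\[x_0+\{c_1q+c_2q^2+\cdots+c_Mq^M\colon c_a\in[L]\}.\]
These contain many copies, since $n$ may be taken to be a polynomial in $q$ of lower degree with smaller coefficients. Replacing $q$ by a multiple of a power of $q$ produces a subset of the same kind, at the cost of dividing $M$ by a constant. To accommodate brackets, we use all directions $q^aw$ in which $w$ is a bracket monomial of bounded length in certain integers $u_1,u_2,\ldots$. These integers are chosen so that every fractional part in sight is tiny. The $P_i$ are then polynomials in the coordinates of the progression.

\subsubsection{Inverting bracket multipliers}
The main obstacle is that $n$ and $\lfloor\alpha n+1/2\rfloor$ now point in independent directions. The configuration has become multidimensional, and the Cauchy--Schwarz inequality yields only a directional box norm. We recover a Gowers norm by placing the $u_t$ at widely separated scales. Suppose that $Q$ is a homogeneous bracket polynomial and that $z$ belongs to a much later scale than $u$. Then the part of $Q(u+z)$ which is linear in $z$ is the integer nearest to $\lambda z$, for a real number $\lambda$ determined by $u$. We allow brackets with coefficient $1/\lambda$ at all later scales. The resulting linear maps then have right inverses, so their images contain a common progression.

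These coefficients must be fixed before $q$ is known. This is possible because the estimates of Kravitz, Kuca, and Leng \cite{KKL24} involve only leading homogeneous parts, for which $q$ changes $\lambda$ by an integer factor. We must also prevent $\lambda$ from being too small. We show that this can be done unless $Q$ vanishes on a long stretch of a bracket Bohr set, in which case $Q$ may be discarded.

\subsubsection{Schmidt-type refinement}
It remains to turn a large Gowers norm into a density increment. The inverse theorem \cite{LSSinv} supplies nilsequences. We make them almost constant one layer at a time, following the iterative Schmidt argument of \cite[Section~2]{LSS}, whose nilmanifold form is attributed there to Green and Tao. The removal of nested brackets from the inside out, described in \cite[Section~1]{LSS}, also produces the integers $u_t$.

The correlation with any one nilsequence deteriorates with the rank, and the rank depends on the number of increments. We avoid this circularity by treating many nilsequences at once, in the spirit of Heath-Brown \cite{Hea87}, Szemer\'edi \cite{Sze90}, and Green and Tao \cite{GT09}. This gives an increment independent of the rank.

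\subsection{Organization and notation}\label{sub:notation}
Section~\ref{sec:schmidt} contains the Schmidt-type results, Section~\ref{sec:generators} constructs the integers $u_t$, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

We put $\nint{x}=\lfloor x+1/2\rfloor$ and $\snorm{x}=|x-\nint{x}|$, and $\exp_j$ is the $j$-fold exponential. Implied constants may depend on objects described as fixed. A function is $1$-bounded if it takes values in $[-1,1]$. A random variable $x$ is \emph{$\tau$-invariant under $g$} if the laws of $x$ and $x+g$ are within $\tau$ in total variation. Thus a uniform point of $[L]^I$ is $(\snorm{c}_{\ell^1}/L)$-invariant under $c\in\mb{Z}^I$. Our conventions on nilmanifolds are those of \cite{LSSinv}.

\section{Schmidt-type results for brackets and nilsequences}\label{sec:schmidt}
We need small fractional parts of monomials whose degree grows, so we record a crude bound which is explicit in the degree.

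\begin{lemma}\label{lem:weyl}
Let $\theta_1,\ldots,\theta_n\in\mb{R}$, $e_1,\ldots,e_n\in[m]$, and $\eps\in(0,1/2]$. There is a positive integer $r\le\eps^{-\exp(O(mn))}$ such that $\snorm{\theta_ir^{e_i}}\le\eps$ for all $i$.
\end{lemma}
\begin{proof}
The case $n=1$ is the classical argument. Let $R=\lfloor\eps^{-W}\rfloor$, where $W=C^m$ and $C$ is a large absolute constant, and suppose that $\snorm{\theta r^e}>\eps$ for all $r\in[R]$. Testing against a Fej\'er kernel gives $1\le h\le\eps^{-2}$ with $|\mb{E}_{r\in[R]}\exp(2\pi ih\theta r^e)|\gg\eps^2$. By Weyl differencing, a proportion $\eta=\eps^{O(2^e)}$ of the tuples $a\in[-R,R]^{e-1}$ satisfy $\snorm{e!h\theta a_1\cdots a_{e-1}}\le1/(\eta R)$. Remove the $a_i$ one at a time using Vinogradov's lemma \cite[Lemma~3.2]{GT12} and the pigeonhole principle. Each removal gains a factor $R$ and raises $\eta$ to an absolute power. We obtain $1\le q\le\eps^{-C_1^e}$ with $\snorm{q\theta}\le\eps^{-C_1^e}R^{-e}$, for an absolute $C_1$. If $C$ is large then $q\le R$ and $\snorm{\theta q^e}\le\eps$, a contradiction.

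In general, choose $r_1$ for the first $n-1$ monomials with precision $\eps^{1+mW}$. Then choose $r_2\le\eps^{-W}$ for the coefficient $\theta_nr_1^{e_n}$ with precision $\eps$, and take $r=r_1r_2$. The exponents satisfy $K_n\le(1+mW)K_{n-1}+W$, which gives the bound.
\end{proof}

\begin{definition}\label{def:word}
Let $\Theta\subseteq\mb{R}$ be finite. \emph{Words over $\Theta$} are the following formal expressions. A variable is a word of length $1$ and degree $1$. A product $pp'$ of words is a word, with lengths and degrees added. If $p$ is a word and $\theta\in\Theta$, then $\nint{\theta p}$ is a word of the same degree and of length one greater.

A \emph{form} of degree $e$ is an integer combination of one-variable words of degree $e$. We let $B(\Theta,m,X)$ be the set of $n\in\mb{Z}$ such that $\snorm{\theta p(n)}\le1/X$ for all $\theta\in\Theta$ and all one-variable words $p$ over $\Theta$ of length at most $m$.
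\end{definition}

There are at most $(|\Theta|+v+2)^{2m}$ words of length at most $m$ in $v$ variables. A one-variable word $p$ of degree $e$ has $e$ occurrences of its variable, and $p(n_1,\ldots,n_e)$ denotes the result of substituting for them separately. For integers $c_i,n_i$ with $\sum|c_i|\snorm{\theta n_i}<1/2$ we have $\nint{\theta\sum c_in_i}=\sum c_i\nint{\theta n_i}$. By induction on $p$, it follows that
\begin{equation}\label{eq:expand}
p\Big(\sum_ic_in_i\Big)=\sum_{i_1,\ldots,i_e}c_{i_1}\cdots c_{i_e}\,p(n_{i_1},\ldots,n_{i_e})
\end{equation}
provided that for every bracket $\nint{\theta p'}$ in $p$, of degree $f$ say, the quantity
\begin{equation}\label{eq:small}
\sum_{i_1,\ldots,i_f}|c_{i_1}\cdots c_{i_f}|\cdot\snorm{\theta p'(n_{i_1},\ldots,n_{i_f})}
\end{equation}
is less than $1/2$. Whenever $p'$ obeys \eqref{eq:expand}, the quantity \eqref{eq:small} bounds $\snorm{\theta p'(\sum c_in_i)}$.

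\begin{lemma}\label{lem:reduce}
Let $P$ be admissible. There are $\Theta,d,X$ and a finite set $\mc{P}$ of integer combinations of one-variable words over $\Theta$, of length at most $d$, such that $P(n)\in\{P'(n)\colon P'\in\mc{P}\}$ for every $n\in B(\Theta,d,X)$.
\end{lemma}
\begin{proof}
We first prove this for all generalized polynomials, allowing each member of $\mc{P}$ an additional integer constant term. That property is preserved by sums and products. For \eqref{eq:floor}, adjoin the $\theta_i$ to $\Theta$. If $P_i(n)=b_i+\sum_pc_{i,p}p(n)$, then
\[\Big\lfloor\sum_i\theta_iP_i(n)+\kappa\Big\rfloor=\sum_{i,p}c_{i,p}\nint{\theta_ip(n)}+\Big\lfloor\sum_i\theta_ib_i+\kappa+O(1/X)\Big\rfloor,\]
and the last term takes finitely many values. It vanishes if all $b_i=0$, $0<\kappa<1$, and $X$ is large. Hence the generalized polynomials for which no constant terms are needed form an ideal containing $n$ and closed under \eqref{eq:floor} with $0<\kappa<1$.
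\end{proof}

\begin{lemma}\label{lem:bohr}
For $X\ge3$, the set $B(\Theta,m,X)$ contains a positive integer $n\le X^K$, where $K=\exp((|\Theta|+2)^{O(m)})$.
\end{lemma}
\begin{proof}
List the pairs $(\theta,p)$ in order of the length of $p$. Suppose that for every $\eps\le1/3$ some positive $n\le\eps^{-K_j}$ satisfies $\snorm{\theta p(n)}\le\eps$ for the first $j$ pairs. Let $W=\exp(O(m))$ be the exponent for one monomial in Lemma~\ref{lem:weyl}, and choose such an $n$ with precision $\eps^{1+mW}$. For $r\le\eps^{-W}$, \eqref{eq:expand} gives $p(rn)=r^{\deg p}p(n)$ for the words in the first $j+1$ pairs, since each bracket inside these words comes from an earlier pair. Thus $rn$ satisfies the first $j$ conditions with precision $\eps$, and Lemma~\ref{lem:weyl} provides an $r$ for which it satisfies the next one. So $K_{j+1}\le(1+mW)K_j+W$, and the result follows.
\end{proof}

We now turn to nilsequences. Let $I$ be a finite set with weights $a(\iota)\in[M]$ for $\iota\in I$. An \emph{$L$-cell} of \emph{ratio} $r\in\mb{N}$ is a set
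\[c_0+\{(r^{a(\iota)}c_\iota)_{\iota\in I}\colon c\in[L]^I\}\subseteq\mb{Z}^I.\]
A cell in the coordinates $c$ of another cell is again a cell. A nilsequence on $\mb{Z}^I$ will mean a function $F(g(\phi(c))\Gamma)$, where $\phi\colon\mb{Z}^I\to\mb{Z}$ is affine and $g$ is a polynomial sequence on a filtered nilmanifold $G/\Gamma$. The next lemma is the analogue of \cite[Lemma~2.1]{LSS} for cells.

\begin{lemma}\label{lem:cells}
Fix $s\ge1$, and let $C$ be large in terms of $s$. Let $D\ge\max(|I|,M,2)$ and $E\ge2$. Let $\psi_1,\ldots,\psi_T$ be nilsequences on $\mb{Z}^I$ of degree at most $s$, dimension at most $D$, and complexity and Lipschitz norm at most $E$. Suppose that
\[L\ge E^{D^C}\qquad\text{and}\qquad\ell\ge L^{\exp(TD^C)}.\]
Then there is a random $L$-cell contained in $[\ell]^I$ such that:
\begin{itemize}
\item a uniform point of the random cell is within $1/L$ of uniform on $[\ell]^I$ in total variation;
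\item each $\psi_t$ varies by at most $1/L$ on the cell.
\end{itemize}
\end{lemma}
\begin{proof}
We first describe one round of refinement. Suppose that we are given at most $TD$ real polynomials of degree at most $j\in[s]$ on $[\ell_1]^I$, and a length $\ell_2\ge L$. On a cell of ratio $r$, the coefficient $\theta$ of a monomial of degree $j$ becomes $\theta r^e$ for some $e\in[sM]$, whatever the base point. Lemma~\ref{lem:weyl} gives $r\le\ell_2^{\exp(TD^{O(1)})}$ which puts all these new coefficients within $\ell_2^{-s-4}$ of integers. On any $\ell_2$-cell of ratio $r$, each polynomial is then the sum of a polynomial of degree at most $j$ with integer coefficients, a real polynomial of degree less than $j$, and an error at most $L^{-3}$.

Choose the cell uniformly among those of ratio $r$ contained in $[\ell_1]^I$. A uniform point of it is within $O(Dr^M\ell_2/\ell_1)$ of uniform. This is at most $L^{-2}$ if $\ell_1\ge\ell_2^{\exp(TD^{O(1)})}$. The hypothesis on $\ell$ permits $s^2$ successive rounds ending at length $L$, where the choices in each round may depend on the cell already selected.

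For each nilmanifold use Mal'cev coordinates of the second kind, so that $t$ corresponds to $\prod_i\exp(t_iX_i)$. Say that $i$ is in layer $j$ if $X_i\in\log G_j\setminus\log G_{j+1}$. The maps $\mb{Z}^I\to G$ whose coordinates in layer $j$ are polynomials of degree at most $j$ form a group containing $g\circ\phi$; see \cite[Section~6]{GT12}.

Suppose that on the current cell we have a $\Gamma$-valued map $\gamma$ in this group such that the coordinates of $(g\circ\phi)\gamma$ in layers below $j$ are within $sL^{-3}$ of constants in $[0,1]$. Apply $j$ rounds to the coordinates in layer $j$, for all $T$ nilsequences together. On the resulting cell each such coordinate is within $sL^{-3}$ of $m_i(c)+b_i$, where $b_i\in[0,1]$ and $m_i$ is an integer polynomial of degree at most $j$. Multiply $\gamma$ on the right by $\prod_i\exp(-m_i(c)X_i)$, the product being over layer $j$. This leaves the lower layers unchanged, and it subtracts $m_i$ in layer $j$ because $G_j/G_{j+1}$ is abelian.

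After all layers have been treated, every coordinate of $(g\circ\phi)\gamma$ is within $sL^{-3}$ of a constant in $[0,1]$. On elements whose coordinates are bounded by $2$, the metric of $G$ is at most $E^{D^{O(1)}}$ times the distance between coordinates \cite[Lemma~B.3]{Len23}. This gives the second conclusion, and the first follows on adding the errors from the rounds.
\end{proof}

\section{Choosing generators}\label{sec:generators}
In this section we fix a finite set $\Theta_0\subseteq\mb{R}$, an integer $d\ge2$, and a finite set $\mc{Q}$ of forms over $\Theta_0$ whose words have length at most $d$. We assume that $\mc{Q}$ contains the form $n$. Let $X_0$ be a sufficiently large constant.

Let $Q\in\mc{Q}$ have degree $e$. Replace its variable by $t$ and each bracket $\nint{\theta p}$ by $\theta p+\xi_{\theta,p}$. This gives a real polynomial $\Pi(t,\xi)$, which is homogeneous of degree $e$ when $t$ has weight $1$ and $\xi_{\theta,p}$ has weight $\deg p$. With $\xi_{\theta,p}(n)=\nint{\theta p(n)}-\theta p(n)$ we have $Q(n)=\Pi(n,\xi(n))$. We define the \emph{multiplier}
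\[\partial Q(n)=(\partial_t\Pi)(n,\xi(n))\in\mb{R}.\]
On words it obeys $\partial(pp')=p\,\partial p'+p'\,\partial p$ and $\partial\nint{\theta p}=\theta\,\partial p$. We also put
\[p[u;z]=p(z,u,\ldots,u)+p(u,z,\ldots,u)+\cdots+p(u,\ldots,u,z)\]
and extend this linearly to forms.

We first show that a single nonzero value of $Q$ yields a multiplier which is not too small.

\begin{lemma}\label{lem:multiplier}
Let $Q\in\mc{Q}$, $\Theta\supseteq\Theta_0$, $m\ge d$, and $X_0\le X\le Y$. Suppose that $n_0\in B(\Theta,m,2X)$ satisfies $|n_0|\le Y$ and $Q(n_0)\ne0$. Then there is a nonzero $u\in B(\Theta,m,X)$ with
\[|u|\le Y^{K'},\qquad Y^{-K'}\le|\partial Q(u)|\le Y^{K'},\qquad K'=\exp((|\Theta|+2)^{O(m^2)}).\]
\end{lemma}
\begin{proof}
Let $\Theta^+$ consist of $\Theta$ and the values at $n_0$ of all one-variable words over $\Theta$ of length at most $m$. Use Lemma~\ref{lem:bohr} to choose a positive $z\in B(\Theta^+,m,Y^{4m})$. Multiplication by an integer $\theta$ is the operation $\nint{\theta\,\cdot}$. Hence a word $w$ over $\Theta$ in $n_0$ and $z$, which contains $z$ and has length at most $m$, has the same value as a word over $\Theta^+$ in $z$ alone of no greater length. So $\snorm{\theta w}\le Y^{-4m}$ for $\theta\in\Theta$.

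Let $e=\deg Q$ and $\xi_0=\xi(n_0)$. By \eqref{eq:expand} and \eqref{eq:small}, for $h\in\{0,\ldots,e\}$ we have $n_0+hz\in B(\Theta,m,X)$ and
\[\xi(n_0+hz)=\xi_0+\zeta(h).\]
Here $\zeta_{\theta,p}$ is a polynomial of degree at most $\deg p$, without constant term and with coefficients $O(Y^{-4m})$.

Since $X_0$ is large, $|\Pi(0,\xi_0)|\le1/2$, whereas $|\Pi(n_0,\xi_0)|\ge1$. Taylor expansion about $n_0$ therefore gives $j\in[e]$ with $|\partial_t^j\Pi(n_0,\xi_0)|\gg Y^{-e}$. Now
\[\partial Q(n_0+hz)=\sum_{i\ge0}\frac{(hz)^i}{i!}\,\partial_t^{i+1}\Pi(n_0,\xi_0+\zeta(h)),\]
and the right side is a polynomial in $h$ of degree at most $e-1$. Its coefficient of $h^{j-1}$ is
\[z^{j-1}\bigg(\frac{\partial_t^j\Pi(n_0,\xi_0)}{(j-1)!}+O(Y^{e-4m})\bigg),\]
which has size $\gg Y^{-e}$. At least $e$ of the values of $h$ have $n_0+hz\ne0$. By interpolation, one of them gives $u=n_0+hz$ with $|\partial Q(u)|\gg Y^{-e}$. The upper bounds follow from the bound on $z$ and from $|\partial Q(u)|\ll|u|^{e}$.
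\end{proof}

\begin{definition}\label{def:system}
A \emph{system} consists of nonzero integers $u_1,\ldots,u_n$, called generators, and finite sets of reals $\Theta_0\subseteq\Theta_1\subseteq\cdots\subseteq\Theta_n$. The \emph{level} of a word in the generators is the largest $t$ such that $u_t$ occurs in it. A \emph{word of the system} is one in which every bracket $\nint{\theta w}$ has $\theta\in\Theta_t$, where $t$ is the level of $w$.
\end{definition}
We use the same symbol for a word and its value. Distinct words count separately even if their values agree.

\begin{prop}\label{prop:system}
Let $J\ge1$, $M\ge\max(J,d)$, and $R\ge X_0$. There are a nonempty $\mc{A}\subseteq\mc{Q}$ and a system whose generators form $J$ consecutive blocks, the $j$th block having one generator $u_{j,Q}$ for each $Q\in\mc{A}$, with the following properties.
\begin{enumerate}
\item There are at most $\exp(M^{O(1)})$ words of the system of length at most $M$, and each has absolute value at most $R^{\exp_2(M^{O(1)})}$.
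\item Let $y=\sum c_ww$ be an integer combination of these words with $\sum|c_w|\le R$. Then $y\in B(\Theta_0,d,X_0)$, every word occurring in $\mc{Q}$ obeys \eqref{eq:expand} at $\sum c_ww$, and $Q(y)=0$ for all $Q\in\mc{Q}\setminus\mc{A}$.
\item Let $u=u_{j,Q}$ and $\lambda=\partial Q(u)$. Then $\lambda\ne0$. If $w$ is a word of the system of length at most $M$ whose level exceeds that of $u$, then $\nint{\lambda^{-1}w}$ is a word of the system and
\[Q[u;\nint{\lambda^{-1}w}]=w.\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $K=\exp_2(M^C)$ with $C$ large. Put $K_{|\mc{Q}|}=K$ and $K_a=(KK_{a+1})^{J|\mc{Q}|+2}$ for $0\le a<|\mc{Q}|$.

We make a sequence of attempts. At the start of attempt $a$ we have a set $B=B(\Theta,m,X)$ and a collection $\mc{D}$ of $a$ forms from $\mc{Q}$ which vanish at all $n\in B$ with $|n|\le X^{K_a}$. The parameters satisfy
\[\Theta_0\subseteq\Theta\subseteq[-X,X],\quad|\Theta|\le\exp(M^{O_a(1)}),\quad m=dM^a,\quad X\ge R,\quad X^{K_a}\le R^{K_0}.\]
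For $a=0$ take $B=B(\Theta_0,d,R)$ and $\mc{D}=\emptyset$. By Lemma~\ref{lem:bohr} the form $n$ never belongs to $\mc{D}$, so always $a<|\mc{Q}|$.

\medskip\noindent\textbf{Step 1: One attempt.}
Put $\mc{A}=\mc{Q}\setminus\mc{D}$, and let $Q_1,\ldots,Q_{J|\mc{A}|}$ run through $\mc{A}$ cyclically. Set
\[m'=mM,\qquad\Theta_1=\Theta,\qquad X_1=X^{m+1},\qquad X_{t+1}=X_t^{KK_{a+1}}.\]
Suppose that $u_1,\ldots,u_{t-1}$ and $\Theta_t$ have been chosen. Let $\Theta_t^+$ consist of $\Theta_t$ and the values of all words of the system with level less than $t$ and length at most $m'$. Then $|\Theta_t^+|\le\exp(M^{O_a(1)})$, and we shall maintain $\Theta_t^+\subseteq[-X_t,X_t]$. Consider $B'=B(\Theta_t^+,m',2X_t)\subseteq B$.

If $Q_t$ vanishes at all $n\in B'$ with $|n|\le(2X_t)^{K_{a+1}}$, we abandon the attempt and start attempt $a+1$ with $B'$ and $\mc{D}\cup\{Q_t\}$. This is allowed because $(2X_t)^{K_{a+1}}\le X^{K_a}$.

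Otherwise Lemma~\ref{lem:multiplier} gives a nonzero $u_t\in B(\Theta_t^+,m',X_t)$. Put $\lambda_t=\partial Q_t(u_t)$ and $\Theta_{t+1}=\Theta_t\cup\{\lambda_t^{-1}\}$. Since $C$ is large, the lemma ensures that
\begin{equation}\label{eq:sizes}
\max(|u_t|,|\lambda_t|,|\lambda_t|^{-1},X_t)\le X_{t+1}^{1/(4m')}.
\end{equation}
In particular $\Theta_{t+1}^+\subseteq[-X_{t+1},X_{t+1}]$.

\medskip\noindent\textbf{Step 2: Verifying the conclusions.}
As $a<|\mc{Q}|$, some attempt runs to completion. Its words of length at most $m'$ are bounded by $X_{J|\mc{A}|+1}\le X^{K_a-1}$, which proves (1). A word of level $t$ and length at most $m'$ has the same value as a word over $\Theta_t^+$ in $u_t$ alone, of no greater length. Hence
\begin{equation}\label{eq:fine}
\snorm{\theta w}\le1/X_t\qquad\text{if $w$ has level $t$ and length at most $m'$, and $\theta\in\Theta_t$.}
\end{equation}

Let $y$ be as in (2). Substituting words of length at most $M$ into a word over $\Theta$ of length at most $m$ gives a word of the system of length at most $m'$. So each quantity \eqref{eq:small} is at most $R^m/X_1\le1/X$. This proves the expansion and shows that $y\in B\subseteq B(\Theta_0,d,X_0)$. Since also $|y|\le X^{K_a}$, the forms in $\mc{D}$ vanish at $y$.

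For (3), let $u=u_t$ and $z=\nint{\lambda_t^{-1}w}$. In the words making up $Q[u;z]$, every subword containing $z$ has level greater than $t$ and length at most $M+d\le m'$. By \eqref{eq:fine}, for subwords $p,p'$ of $Q$ we have
\[\nint{\theta p}[u;z]=\theta\,p[u;z]+O(1/X_{t+1}),\qquad(pp')[u;z]=p[u;z]p'(u)+p(u)p'[u;z].\]
Comparing with the rules for $\partial$ gives $Q[u;z]=\lambda_tz+O(|u|^d/X_{t+1})$. Also $|\lambda_tz-w|\le|\lambda_t|/X_{t+1}$ by \eqref{eq:fine}. By \eqref{eq:sizes} the integers $Q[u;z]$ and $w$ differ by less than $1$, so they are equal.
\end{proof}

\section{Completing the proof}\label{sec:proof}
We first derive two analytic lemmas from known results, and then carry out the density increment.

\subsection{Box norms and a dense model}\label{sub:preliminaries}
Suppose that $\mb{Z}^D$ acts on a probability space by measure-preserving maps, written additively. For a $1$-bounded $f$ and finite multisets $E_1,\ldots,E_s\subseteq\mb{Z}^D$, put
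\[\mc{B}(f;E_1,\ldots,E_s)=\mb{E}_x\,\mb{E}_{h_i^0,h_i^1\in E_i}\prod_{\omega\in\{0,1\}^s}f(x+h_1^{\omega_1}+\cdots+h_s^{\omega_s}).\]
This is the $2^s$th power of a box norm. For each $i$ it is an average of quantities $\snorm{\mb{E}_{h\in E_i}f'(\cdot+h)}_{L^2}^2$. It is therefore nonnegative, and it does not increase if $E_i$ is replaced by a sum $E_i+E'$.

We use two results of Kravitz, Kuca, and Leng: box norm control of polynomial progressions \cite[Theorem~1.1]{KKL24} and concatenation of general box norms \cite[Section~4]{KKL24}. They are stated there for finitely supported functions. The following versions result from applying them on large boxes in each orbit and averaging; in the first part one takes the $\beta_{j,i}$ as coordinate directions.

\begin{theorem}\label{thm:KKL}
Let $\eta\in(0,1/2)$, and let all functions be $1$-bounded.
\begin{enumerate}
\item Given $k,d$ there are $t,C$ with the following property. Let $e_j\in[d]$, $\beta_{j,i}\in\mb{Z}^D$, and $H\ge\eta^{-C}$. If
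\[\Big|\mb{E}_x\mb{E}_{n\in[H]}f_0(x)\prod_{j=1}^kf_j\Big(x+\sum_{i=1}^{e_j}n^i\beta_{j,i}\Big)\Big|\ge\eta,\]
then $\mc{B}(f_0;\ldots)\ge\eta^C$ for the multisets $\{h\beta_{j,e_j}\colon|h|\le H^{e_j}\}$, $j\in[k]$, each repeated $t$ times.
\item Given $s,\ell$ there are $t\ge\ell$ and $C$ with the following property. If $b$ ranges over a finite set and $\mb{E}_b\mc{B}(f;E_{1,b},\ldots,E_{s,b})\ge\eta$, then
\[\mb{E}_{b_1,\ldots,b_t}\,\mc{B}\bigg(f;\Big(\sum_{i\in S}E_{j,b_i}\Big)_{j\in[s],\ S\subseteq[t],\ |S|=\ell}\bigg)\ge\eta^C.\]
\end{enumerate}
\end{theorem}

Together they give control along any chosen coefficient of top degree of a polynomial in several variables.

\begin{lemma}\label{lem:control}
Fix $k,d,r$. There are $m,C$ such that the following holds for $\eta\in(0,1/2)$ and integers $H\ge\eta^{-C}$. For $j\in[k]$, let $R_j\in\mb{Z}[a_1,\ldots,a_r]$ have degree at most $e_j\in[d]$, and let $g_j$ be its coefficient at some monomial of degree $e_j$. Let $x$ be a random integer which is $H^{-d-4}$-invariant under every coefficient of every $R_j$. If $f_0,\ldots,f_k$ are $1$-bounded and
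\[\Big|\mb{E}_x\mb{E}_{a\in[H]^r}f_0(x)\prod_{j=1}^kf_j(x+R_j(a))\Big|\ge\eta,\]
then there are $c_{j,l}\in[H]$, for $j\in[k]$ and $l\in[m]$, such that
\[\Big|\mb{E}_x\prod_{\omega\in\{0,1\}^{k\times m}}f_0\Big(x+\sum_{j,l}\omega_{j,l}c_{j,l}g_j\Big)\Big|\ge1/H.\]
\end{lemma}
\begin{proof}
Absorb the constant terms into the $f_j$. Let $\mb{Z}^D$ have a basis vector $\mathbf{e}_{j,\gamma}$ for each $j$ and each monomial $a^\gamma$ with $1\le|\gamma|\le e_j$. Let $\pi\colon\mb{Z}^D\to\mb{Z}$ send $\mathbf{e}_{j,\gamma}$ to the corresponding coefficient of $R_j$, and let $\mathbf{e}_j$ be the basis vector corresponding to $g_j$.

Take $c$ uniform in $(\mb{Z}/H^{d+2}\mb{Z})^D$, identified with $[H^{d+2}]^D$, and let $\mb{Z}^D$ act on pairs $(x,c)$ by translating $c$. Put $\tilde f_j(x,c)=f_j(x+\pi(c))$. Consider a product of boundedly many translates of the $\tilde f_j$ by vectors of size $O(H^d)$. Its average is within $O(H^{-2})$ of the corresponding average of the $f_j$ over $x$. We may therefore work in this measure-preserving action, with the polynomials $\sum_\gamma a^\gamma\mathbf{e}_{j,\gamma}$.

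Let $H_1$ be a large power of $1/\eta$ and $H_2$ a large power of $H_1$, both rounded to integers; then take $C$ large. For any $b\in[H_1]^r$, replace $a$ by $a+nb$, average over $n\in[H_2]$, and fix the best $a$. The coefficient of $n^{e_j}$ is
\[\beta_j(b)=\sum_{|\gamma|=e_j}b^\gamma\mathbf{e}_{j,\gamma}.\]
Theorem~\ref{thm:KKL}(1) gives $\mc{B}(\tilde f_0;\ldots)\ge\eta^{O(1)}$ for repeated copies of $E_{j,b}=\{h\beta_j(b)\colon|h|\le H_2^{e_j}\}$. Apply Theorem~\ref{thm:KKL}(2) with $\ell=(d+1)^r$.

Distinct monomials are linearly independent. By the Schwartz--Zippel lemma, all but a proportion $O(1/H_1)$ of the tuples $(b_1,\ldots,b_t)$ therefore have the following property: for all $j$ and $S$, the vectors $(\beta_j(b_i))_{i\in S}$ have the same rational span as $(\mathbf{e}_{j,\gamma})_{|\gamma|=e_j}$. Fix such a tuple for which the box norm is at least $\eta^{O(1)}$. By Cramer's rule there is a positive integer $\kappa_{j,S}\le H_1^{O(1)}$ such that $\kappa_{j,S}\mathbf{e}_j$ is an integer combination of these vectors with coefficients at most $H_1^{O(1)}$ in size.

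Adding the multiset $\kappa_{j,S}\mathbf{e}_j\cdot[H_1]$ to $\sum_{i\in S}E_{j,b_i}$ thus changes its distribution by at most $H_1^{O(1)}/H_2$. By monotonicity, $\mc{B}(\tilde f_0;\ldots)\ge\eta^{O(1)}$ for the multisets $\kappa_{j,S}\mathbf{e}_j\cdot[H_1]$ themselves. Each $j$ has the same bounded number $m$ of them, and the exponent does not depend on the choice of $H_1,H_2$. Terms with $h_i^0=h_i^1$ for some $i$ contribute $O(1/H_1)$. Choose the largest remaining term, interchange $h_i^0$ and $h_i^1$ where necessary to make the differences positive multiples of the $\mathbf{e}_j$, and translate by $-\sum_i h_i^0$.
\end{proof}

Our other input is the inverse theorem of Leng, Sah, and Sawhney \cite[Theorem~1.2]{LSSinv}. By taking a real or imaginary part and rescaling, we may state it for real functions.

\begin{theorem}\label{thm:inverse}
Fix $s\ge2$. Let $\eta\in(0,1/4)$ and let $f$ be $1$-bounded with $\snorm{f}_{U^s[N]}\ge\eta$. There is a $1$-bounded nilsequence $\psi$ of degree $s-1$ with
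\[\mb{E}_{n\in[N]}f(n)\psi(n)\ge\exp(-\log(1/\eta)^{O(1)}).\]
Its dimension is at most $\log(1/\eta)^{O(1)}$, and its complexity and Lipschitz norm are at most $\exp(\log(1/\eta)^{O(1)})$.
\end{theorem}

For $f\colon[s\ell]^I\to\mb{R}$ define the cut norm
\[\snorm{f}_{\square}=\sup\Big|\mb{E}_{v_1,\ldots,v_s\in[\ell]^I}f(v_1+\cdots+v_s)\prod_{i=1}^sb_i(v_1,\ldots,v_s)\Big|,\]
where each $b_i$ is $1$-bounded and does not depend on $v_i$. The iteration in the next proof is the boosting argument familiar from dense model theorems; compare \cite{TTV09}.

\begin{lemma}\label{lem:model}
Fix $s\ge2$ and let $C$ be large in terms of $s$. Let $I$ be nonempty with weights in $[M]$, let $\rho\in(0,1/4)$, and let $D\ge\max(|I|,M,1/\rho)$. Suppose that $L\ge\exp(D^C)$ and $\ell\ge L^{\exp_2(D^C)}$. If $F\colon[s\ell]^I\to[0,1]$ has mean at most $\alpha$ on every $L$-cell in its domain, then there is $g\colon[s\ell]^I\to[0,\alpha]$ with $\snorm{F-g}_\square\le\rho$.
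\end{lemma}
\begin{proof}
We may assume that $\alpha\le1$. Give $\Omega=[s\ell]^I$ the uniform probability measure. Reading coordinates as digits in base $s\ell$ gives a linear map $\phi$ which sends $\Omega$ bijectively onto an interval. Suppose that $f$ is $1$-bounded with $\snorm{f}_\square>\rho$. The set $\phi([\ell]^I)$ has density at least $\exp(-O(D))$ in $\mb{Z}/2^s|\Omega|\mb{Z}$, and its indicator in each variable can be absorbed into one of the $b_i$. So $s$ applications of Cauchy--Schwarz show that $f\circ\phi^{-1}$ has $U^s$-norm at least $\exp(-O(D))$. Theorem~\ref{thm:inverse} gives a $1$-bounded nilsequence $\psi$ on $\mb{Z}^I$ with
\[\langle f,\psi\rangle\ge\sigma=\exp(-D^{O(1)}).\]
It has dimension $D^{O(1)}$, and complexity and Lipschitz norm at most $\exp(D^{O(1)})$.

Suppose that the lemma fails, and put $g_0=0$ and $T=\lceil5\sigma^{-2}\rceil$. For $0\le t<T$, choose $\psi_t$ as above with $\langle F-g_t,\psi_t\rangle\ge\sigma$. Let $g_{t+1}$ be $g_t+\sigma\psi_t/2$ truncated to $[0,\alpha]$.

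Apply Lemma~\ref{lem:cells} to $\psi_0,\ldots,\psi_{T-1}$ on $\Omega$, and choose a uniform point of the random cell. Let $g^\ast(c)\in[0,\alpha]$ be the conditional expectation of the mean of $F$ on the cell, given that the point is $c$; set $g^\ast(c)=0$ if that event is null. The two conclusions of Lemma~\ref{lem:cells} give $|\langle F-g^\ast,\psi_t\rangle|=O(1/L)$. Hence $\langle g^\ast-g_t,\psi_t\rangle\ge\sigma/2$. Truncation does not increase the distance to $g^\ast$, so
\[\snorm{g^\ast-g_{t+1}}_{L^2}^2\le\snorm{g^\ast-g_t}_{L^2}^2-\sigma^2/4.\]
This cannot hold for all $t<T$.
\end{proof}

\subsection{The density increment}\label{sub:increment}
Apply Lemma~\ref{lem:reduce} to each member of the family in Theorem~\ref{thm:main}, and replace the family by the union of the sets $\mc{P}$. After renaming, $P_0=0,P_1,\ldots,P_k$ are integer combinations of words of length at most $d\ge2$ over a set $\Theta_0$. It suffices to find \eqref{eq:pattern} with $n\in B(\Theta_0,d,X_0)$, where $X_0$ is a large constant. Write $P_i^{(e)}$ for the part of $P_i$ of degree $e$. Let $\mc{Q}$ consist of $n$ and all the forms $P_j^{(e)}-P_i^{(e)}$.

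Let $\delta\in(0,1/2)$. With constants $C_1,C_2,C_3$, each sufficiently large in terms of the preceding ones, put
\begin{gather*}
\rho=\delta^{C_1},\qquad J=\lceil1/\rho\rceil+2,\qquad M_i=(2d^2)^{J-i},\qquad M=M_0,\qquad D=\exp(M^{C_2}),\\
K=\lceil\exp_2(D^{C_3})\rceil,\qquad L_J=\lceil\exp(D^{C_3})\rceil,\qquad L_i=L_{i+1}^{4dK},\qquad R=L_1^{M^3}.
\end{gather*}
Take $\mc{A}$ and a system from Proposition~\ref{prop:system}. For $i\in[J]$, let $I_i$ be the set of pairs $(w,a)$ such that $a\in[M_i]$ and $w$ is a word of the system of length at most $M_i$ whose level lies in block $i$ or later. The pair $(w,a)$ has weight $a$, and $|I_i|\le D$. For $c\in\mb{Z}^{I_i}$ put
\[\pi_q(c)=\sum_{(w,a)\in I_i}c_{w,a}\,q^aw.\]
A \emph{progression of stage $i$} is a multiset $x_0+\pi_q([L_i]^{I_i})$ with $x_0\in\mb{Z}$ and $1\le q\le L_1^{(2d)^i}$. Densities on it are counted with multiplicity.

\begin{lemma}\label{lem:increment}
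Let $i<J$, and let $A\subseteq\mb{Z}$ have density $\delta'\ge\delta/2$ on a progression of stage $i$. Then one of the following holds:
\begin{itemize}
\item $A$ contains \eqref{eq:pattern} for some positive $n\in B(\Theta_0,d,X_0)$;
\item $A$ has density at least $\delta'+\rho$ on a progression of stage $i+1$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Lemma~\ref{lem:increment}]
We have $M\le\exp(\delta^{-O(1)})$, $D\le\exp_2(\delta^{-O(1)})$, and $K\le\exp_4(\delta^{-O(1)})$. Hence $L_1$ and $R$ are at most $\exp_5(\delta^{-O(1)})$. By Proposition~\ref{prop:system}(1), the same bound holds for the absolute value of every element of $\pi_1([L_1]^{I_1})$.

Suppose that $N\ge\exp_5(\delta^{-C})$ with $C$ large, so that these elements are at most $N/2$ in size. Let $A\subseteq[N]$ have $|A|\ge\delta N$. At most $2N$ translates of $\pi_1([L_1]^{I_1})$ meet $[N]$, so $A$ has density at least $\delta/2$ on one of them. The second alternative of Lemma~\ref{lem:increment} cannot occur $J-1$ times in succession, since $(J-1)\rho>1$. Thus $A$ contains the configuration. Taking $\delta=(\log_5N)^{-1/C}$ proves the theorem.
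\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:increment}]
Assume that both alternatives fail. Put $L=L_{i+1}$ and $\ell=L^K$, so that $L_i=\ell^{4d}$. Let $x$ be a uniform point of the given progression, and let $q$ be its parameter. Call an error \emph{negligible} if it is at most $L^{O(1)}/\ell$; such an error is less than $1/L$. We shall use repeatedly that
\begin{equation}\label{eq:invariance}
\text{$x$ is invariant up to a negligible error under $\pi_q(c)$ if $c\in\mb{Z}^{I_i}$ and $\textstyle\sum|c_{w,a}|\le L^{O(1)}\ell^{3d}$.}
\end{equation}

\noindent\textbf{Step 1: Counting configurations.}
Let $I'\subseteq I_i$ consist of the pairs $(w,a)$ for which $a$ and the length of $w$ are both at most $M_i/d=2dM_{i+1}$. Choose $y\in\mb{Z}^{I'}$ with independent coordinates, where $y_{w,a}$ is uniform on $[\ell^3]$ if $w\ge0$ and on $-[\ell^3]$ otherwise. Then $n=\pi_q(y)$ is positive, because the generators are nonzero. Since $\sum|y_{w,a}|q^a\le R$, Proposition~\ref{prop:system}(2) applies to $n$. In particular $n\in B(\Theta_0,d,X_0)$.

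For $Q\in\mc{Q}$ of degree $e$, define a homogeneous polynomial on $\mb{Z}^{I'}$ by
\[\widetilde Q(y)=\sum y_{w_1,a_1}\cdots y_{w_e,a_e}\,q^{a_1+\cdots+a_e}\,Q(w_1,\ldots,w_e).\]
Then $Q(n)=\widetilde Q(y)$, and this vanishes unless $Q\in\mc{A}$. Each coefficient of $\widetilde Q$ is the image under $\pi_q$ of a vector in $\mb{Z}^{I_i}$ whose entries have absolute sum $O(1)$.

Call $j,j'\in\{0,\ldots,k\}$ \emph{separated} if $P_j^{(e)}-P_{j'}^{(e)}\in\mc{A}$ for some $e$ and $P_{j'}^{(e)}-P_j^{(e)}\in\mc{A}$ for some $e$. Indices which are not separated have $P_j(n)=P_{j'}(n)$ for every value of our random $n$. Let $\mc{S}$ be a maximal set of pairwise separated indices. Since the first alternative fails,
\[\mb{E}_{x,y}\prod_{j\in\mc{S}}1_A(x+P_j(n))=0.\]
Moreover $|\mc{S}|\ge2$, as otherwise all $P_j(n)$ vanish and any point of $A$ gives a configuration.

Replace the factors by $\delta'$ one at a time. One of the resulting terms has absolute value at least $(\delta/2)^{k+1}/(k+1)$ and contains the factor $f(x+P_{j_0}(n))$, where $f=1_A-\delta'$. Translate $x$ by $-P_{j_0}(n)$ using \eqref{eq:invariance}, and relabel the other indices as $1,\ldots,k'$. We obtain $1$-bounded $f_j$ with
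\begin{equation}\label{eq:count}
\Big|\mb{E}_{x,y}f(x)\prod_{j=1}^{k'}f_j(x+G_j(y))\Big|\gg\delta^{k+1}.
\end{equation}
Here, after dropping the forms outside $\mc{A}$, each $G_j$ equals $\widetilde Q_j$ for some $Q_j\in\mc{A}$ of degree $e_j$, plus polynomials $\widetilde Q$ of lower degree.

\medskip\noindent\textbf{Step 2: Passing to linear maps.}
Let $\mathbf{u}_j\in\mb{Z}^{I'}$ be the basis vector indexed by $(u_{i,Q_j},1)$. Fix $z_1,\ldots,z_{k'}\in[\ell^2]^{I'}$, and let $H=\delta^{-O(1)}$ be large enough for Lemma~\ref{lem:control}. At a negligible cost in \eqref{eq:count} we may replace $y$ by
\[y+\sum_{j=1}^{k'}(b_j\mathbf{u}_j+b_j'z_j)\]
and average over $b,b'\in[H]^{k'}$. Fix the best $y$. Then $G_j$ becomes a polynomial in $(b,b')$ of degree at most $e_j$, and \eqref{eq:invariance} applies to all its coefficients. Its coefficient at $b_j^{e_j-1}b_j'$ is $T_j(z_j)$, where
\[T_j(z)=\sum_{(w,a)\in I'}z_{w,a}\,q^{a+e_j-1}\,Q_j[u_{i,Q_j};w].\]
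This is a linear function of $z$ which does not involve $y$.

Apply Lemma~\ref{lem:control} for each $z=(z_1,\ldots,z_{k'})$, and pigeonhole on the integers $c_{j,l}$. Put $c_{\omega,j}=\sum_l\omega_{j,l}c_{j,l}$. There is a $1$-bounded function $\chi$ such that
\begin{equation}\label{eq:linear}
\mb{E}_{x,z}\,\chi(z)\prod_{\omega\in\{0,1\}^{k'\times m}}f\Big(x+\sum_{j=1}^{k'}c_{\omega,j}T_j(z_j)\Big)\ge H^{-k'm-1}.
\end{equation}
The right side is $\delta^{O(1)}$ with an exponent independent of $C_1$, so we may assume it is at least $10\rho$. For each $\omega\ne0$ choose $j(\omega)$ with $c_\omega:=c_{\omega,j(\omega)}\in[mH]$.

\medskip\noindent\textbf{Step 3: Inverting the linear maps.}
Let $\kappa=(mH)!$ and $q'=\kappa q^d$, and note that $\kappa^M\le L$. Put $\lambda_j=\partial Q_j(u_{i,Q_j})$. Define a linear map $S_j\colon\mb{Z}^{I_{i+1}}\to\kappa\mb{Z}^{I'}$ by sending the basis vector indexed by $(w,a)$ to $\kappa^a$ times the one indexed by
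\[\big(\nint{\lambda_j^{-1}w},\ da-e_j+1\big).\]
This pair belongs to $I'$, since the level of $w$ lies beyond block $i$ and $1\le da-e_j+1\le dM_{i+1}$. Proposition~\ref{prop:system}(3) gives
\begin{equation}\label{eq:right-inverse}
T_j(S_jv)=\pi_{q'}(v)\qquad\text{for all $j\in[k']$ and $v\in\mb{Z}^{I_{i+1}}$.}
\end{equation}

Let $s=2^{k'm}$, and take independent uniform $v_\omega\in[\ell]^{I_{i+1}}$, one for each $\omega$. In \eqref{eq:linear} substitute
\[x\mapsto x+\sum_\omega\pi_{q'}(v_\omega),\qquad z_j\mapsto z_j-\sum_{\omega\ne0\colon j(\omega)=j}c_\omega^{-1}S_jv_\omega.\]
Both substitutions have negligible cost. For the first, $\pi_{q'}(v)$ is the image under $\pi_q$ of the vector with entries $\kappa^av_{w,a}$ at $(w,da)$, so \eqref{eq:invariance} applies. For the second, the shifts are integer vectors with entries at most $L^{O(1)}\ell$ in size, while $z_j$ ranges over a box of side $\ell^2$.

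By \eqref{eq:right-inverse}, the factor indexed by $\omega\ne0$ now does not depend on $v_\omega$. The factor $\chi$ does not depend on $v_0$. The remaining factor is $f(x+\pi_{q'}(\sum_\omega v_\omega))$. Writing $F_x(c)=1_A(x+\pi_{q'}(c))$ for $c\in[s\ell]^{I_{i+1}}$, we conclude that
\begin{equation}\label{eq:cut}
\mb{E}_x\snorm{F_x-\delta'}_\square\ge9\rho.
\end{equation}

\noindent\textbf{Step 4: Obtaining the increment.}
An $L$-cell in $[s\ell]^{I_{i+1}}$ has ratio $r\le s\ell\le L_1$. The map $x+\pi_{q'}(\cdot)$ sends it to a translate of $\pi_{q'r}([L]^{I_{i+1}})$. This is a progression of stage $i+1$, because
\[q'r\le L_1^2q^d\le L_1^{(2d)^{i+1}}.\]
Since the second alternative fails, each $F_x$ has mean at most $\delta'+\rho$ on every $L$-cell. Lemma~\ref{lem:model} gives $g_x\le\delta'+\rho$ with $\snorm{F_x-g_x}_\square\le\rho$.

Let $v=\sum_\omega v_\omega$. We have $|g_x-\delta'|\le2\rho+\delta'-g_x$ pointwise, and $\mb{E}_vg_x(v)\ge\mb{E}_vF_x(v)-\rho$. Therefore
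\[\snorm{F_x-\delta'}_\square\le\rho+\mb{E}_v|g_x(v)-\delta'|\le4\rho+\delta'-\mb{E}_vF_x(v).\]
By \eqref{eq:invariance}, $\mb{E}_{x,v}F_x(v)$ differs negligibly from $\delta'$. Hence $\mb{E}_x\snorm{F_x-\delta'}_\square\le5\rho$, which contradicts \eqref{eq:cut}.
\end{proof}

\end{document}
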